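# Twisted endoscopic character relation for supercuspidal $L$-packets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the twisted endoscopic character relation for Kaletha's supercuspidal $L$-packets, for arbitrary $p$-adic reductive groups and twists of arbitrary finite order. We assume that $p$ is large and that the $L$-parameter satisfies a regularity condition on tame inertia. This condition is automatic for toral parameters and for cyclic base change.

## 1. Introduction

Our goal is to show that the supercuspidal $L$-packets constructed by Kaletha are compatible with twisted endoscopic transfer.

Let $G$ be a connected reductive group over a $p$-adic field $F$, with $p$ large. A discrete $L$-parameter which is trivial on $\mathrm{SL}_2$ is called *supercuspidal*. To such a parameter $\phi\colon W_F\to{}^LG$, Kaletha [Kal19, Kal21a] attaches the groups
$$\hat M=Z_{\hat G}(\phi(P_F)),\qquad \hat C=Z_{\hat G}(\phi(I_F))^\circ,\qquad \hat T=Z_{\hat M}(\hat C).$$
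Here $\hat M$ is a Levi subgroup, $\hat C$ is a torus, and $\hat T$ is a maximal torus. With the Galois action given by $\phi$, the torus $\hat T$ is dual to an $F$-torus $S$, which has a stable class of *admissible embeddings* $j\colon S\to G$. Each $j$ gives a supercuspidal representation $\pi_j$ of finite length. The packet $\Pi_\phi$ consists of the constituents of all the $\pi_j$. When $\phi$ is *regular*, the $\pi_j$ are irreducible.

Fintzen–Kaletha–Spice [FKS23] computed the characters of the $\pi_j$, building on [AS09, DR09, DS18, Spi21]. They deduced stability, and the standard endoscopic character relation for endoscopic elements $s\in\hat T$.

We now turn to the twisted setting. Let $\tilde G$ be the twisted space attached to an automorphism $\theta$ of finite order (Section 3.1). Let $(H,\mathcal H,s)$ be an endoscopic datum for $\tilde G$. Suppose that $\phi$ takes values in $\mathcal H$, so that it defines a parameter $\phi_H$ of $H$, or of a $z$-extension of $H$. The expected relation is
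$$\sum_{\gamma}\Delta(\gamma,\delta)\,S\Phi_{\phi_H}(\gamma)=\sum_{\pi\in\Pi_\phi}\Delta^{\mathrm{spec}}_{\phi,\pi}\,\Phi_{\tilde\pi}(\delta)\tag{1.1}$$
for all strongly regular $\delta\in\tilde G(F)$, with constants $\Delta^{\mathrm{spec}}_{\phi,\pi}$ independent of $\delta$. Here $\gamma$ runs over the stable classes of norms of $\delta$, $\Delta$ is the transfer factor, and $S\Phi$ and $\Phi$ are normalized stable and twisted characters.

For real groups, see Mezo [Mez13] and Kaletha–Mezo [KM26]. For $p$-adic groups, Oi [Oi25] computed the twisted characters of *toral* supercuspidal representations, whose Yu datum has Levi sequence $S\subset G$. He used this to prove the following.

**Theorem 1.1** ([Oi26]). *Suppose that $p\gg0$, $G$ is quasi-split, $\theta$ is an involution, and $\phi$ is toral. Then (1.1) holds if $G=\mathrm{GL}_n$, or if $S$ splits over an extension of odd ramification index.*

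Oi leaves open the remaining groups and tori, the depth-zero case, and the regular and non-singular cases. We treat all of these together, subject to one condition:

> **(Reg)** The centralizer in $\hat M$ of $\hat C_H:=Z_{\hat H}(\phi(I_F))^\circ$ is a torus.

**Theorem 1.2** (Theorem 8.3). *Suppose that $p\gg0$. Let $\tilde G$ and $(H,\mathcal H,s)$ be arbitrary, and let $\phi\colon W_F\to\mathcal H$ be a supercuspidal parameter of $G$ satisfying (Reg). Then*
$$\sum_{\gamma}\Delta(\gamma,\delta)\,S\Phi_{\phi_H}(\gamma)=\sum_{j}\Phi_{\tilde\pi_j}(\delta)$$
*for every strongly regular $\delta\in\tilde G(F)$. Here $j$ runs over the $\theta$-stable rational classes of admissible embeddings, and $\tilde\pi_j$ is an explicit extension of $\pi_j$ to $\tilde G(F)$. In particular, (1.1) holds.*

There is no restriction on the order of $\theta$, the ramification of $S$, or the length of the Yu datum. Inner twists and non-reduced restricted root systems are allowed.

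By Lemma 7.2, (Reg) holds whenever $\hat M$ is a torus, for cyclic base change, and for all depth-zero parameters of unramified adjoint groups. In general it can fail only if a root of $\hat M$ has bounded order on tame inertia. When $\theta=1$, it holds for $s\in\hat T$, which is the case treated in [FKS23].

**Corollary 1.3** (Corollary 8.5). *Suppose that $p\gg0$. Let $H$ be any connected reductive $F$-group, $E/F$ a cyclic extension, and $\phi_H$ a parameter of $H$ whose restriction to $W_E$ is supercuspidal. Then the packets of $\phi_H$ and of its base change satisfy the Shintani character relation.*

We state the limits of the result. We do not treat parameters which violate (Reg) or are not discrete for $G$. As in [Oi25], the class $\mathbf a$ of [KS99] is trivial. We determine $\tilde\pi_j$ explicitly in terms of $\Delta$, but we do not compare it with the Whittaker normalization.

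Let us outline the proof. Near a topologically semisimple element $\eta$, both sides of (1.1) are combinations of Fourier transforms of orbital integrals on $\mathfrak g_\eta$. The difficulty, and the source of the restrictions on $G$ and $S$ in Theorem 1.1, is to match the coefficients for all $\eta$ simultaneously. We encode them in a single function on a twisted maximal torus, which we call the *symbol*. It is a twisted character of the torus multiplied by
$$\mathcal D(\delta)=\prod_b\chi_b\bigl(\det(\delta-1\mid W_b)\bigr),$$
where $W_b$ is the weight space of a restricted root $b$. There are then three steps.

1. The twisted character of $\pi_j$ has a symbol. We regard $W_b$ as a skew-hermitian space over the field of definition of $b$. This replaces the root-by-root algorithm of [Oi25] with three short calculations.
2. The transfer factor carries symbols on $H$ to symbols on $\tilde G$.
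3. Transfer of characters is given by transfer of symbols. Waldspurger's theorems show that the transfer is *some* combination of Fourier transforms. We read off its coefficients from its behaviour at infinity in $\mathfrak g_\eta$, so no descent constant has to be computed.

The form of our character formula is modelled on the orbit method for real groups [DHV84, Bou87]. Descent to $G_\eta$ in the twisted setting follows [Oi25], and spinor norms were introduced into this subject in [FKS23].

**Organization of this paper.** Section 2 fixes notation, and Section 3 introduces symbols. Section 4 recalls non-singular supercuspidal representations. Sections 5 and 6 carry out step 1, Section 7 step 2, and Section 8 step 3. Appendix A contains the facts on finite classical groups that we use.

## 2. Notation and assumptions on $p$

### 2.1. Notation

Let $F$ be a finite extension of $\mathbb Q_p$, with residue field $k$ of order $q$ and valuation $\mathrm{val}$. We write $\Gamma$, $W_F$, $I_F$, $P_F$ for its Galois, Weil, inertia and wild inertia groups. Fix a character $\psi$ of $F$ which is trivial on $\mathfrak p_F$ but not on $\mathcal O_F$. For a tame extension $E$, the character $\psi_E=\psi\circ\mathrm{Tr}_{E/F}$ has the same property. The quadratic character of a finite field is denoted by $\mathrm{sgn}$.

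Fraktur letters denote $F$-points of Lie algebras. We write $[g]$ or ${}^g(-)$ for conjugation, $G_\eta$ for the connected centralizer of $\eta$, and $e^Y$ for $\exp Y$. We regard $\mathfrak g_\eta^*$, and $\mathfrak s^*$ for a maximal torus $S$, as the subspaces of $\mathfrak g^*$ fixed by $\eta$ and $S$. Moy–Prasad subgroups are written $G_{x,r}$ and $S_r$. For a root $\alpha$, put $H_\alpha=d\alpha^\vee(1)$.

Put $\Sigma=\Gamma\times\{\pm1\}$. For a root or restricted root $b$, let $F_b$ and $F_{\pm b}$ be the fields of definition of $b$ and $\{\pm b\}$. We call $b$ *asymmetric* if they are equal. Otherwise $b$ is *symmetric*, and it is *ramified* or *unramified* according as $F_b/F_{\pm b}$ is. In that case $\kappa_b$ is the quadratic character of $F_{\pm b}^\times$ attached to $F_b$.

A set of *$\chi$-data* is a $\Gamma$-equivariant family of characters $\chi_b$ of $F_b^\times$ such that $\chi_{-b}=\chi_b^{-1}$, and $\chi_b$ extends $\kappa_b$ for symmetric $b$. All our $\chi$-data are tamely ramified. We call them *minimal* if $\chi_b$ is trivial for asymmetric $b$, unramified for unramified $b$, and $\chi_{2b}=\chi_b$ whenever $2b$ occurs.

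### 2.2. Assumptions on $p$

We assume that $p$ exceeds a constant depending only on $\dim G$, the order $l$ of $\theta$, and the ramification index of $F/\mathbb Q_p$. All auxiliary groups below have dimension bounded in terms of $\dim G$, so we may assume the following for each of them.

- The prime $p$ does not divide $2l$, the order of any finite group of automorphisms of a character lattice, or the order of the torsion in any Kottwitz group. In particular, all maximal tori are tame.
- The bound of [FKS23, Theorem 4.3.5] holds, also over splitting fields of maximal tori. Thus $\exp$ is an equivariant bijection from topologically nilpotent to topologically unipotent elements, compatible with Moy–Prasad filtrations [DR09].
- The prime $p$, and hence $q$, is large enough for the counting arguments in Lemmas 4.1 and 4.2 and Proposition 6.2.

## 3. Twisted spaces

### 3.1. Twisted maximal tori

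Let $G^*$ be a quasi-split connected reductive $F$-group. Let $\theta$ be an $F$-automorphism of order $l$ preserving an $F$-splitting, with maximal torus $T^*$ and Weyl group $\Omega$. Let $G^\dagger$ be the twist of $G^*\rtimes\langle\theta\rangle$ by a cocycle with values in $G^*/Z_{G^*}^\theta$. Write $G$ for its identity component and $\tilde G$ for the component of $\theta$. We assume $\tilde G(F)\neq\emptyset$. The case $\tilde G=G$ is allowed throughout.

An *extension* of a representation $\pi$ of $G(F)$ is a map $\tilde\pi$ from $\tilde G(F)$ to invertible operators such that $\tilde\pi(g\delta g')=\pi(g)\tilde\pi(\delta)\pi(g')$. For $\pi$ of finite length and $\delta$ regular semisimple, we normalize its character by
$$\Phi_{\tilde\pi}(\delta)=|\det(1-[\delta]\mid\mathfrak g/\mathfrak t)|^{1/2}\,\Theta_{\tilde\pi}(\delta),\qquad T=Z_G(G_\delta).$$

A *twisted maximal torus* is the normalizer $\tilde S$ in $\tilde G$ of a Borel pair $(B,S)$ over $\bar F$, where $S$ and $\tilde S$ are defined over $F$ and $\tilde S(F)\ne\emptyset$. Its elements induce a single automorphism $\theta_S$ of $S$. Put $S^\natural=S^{\theta_S,\circ}$, and let $S^\dagger$ be the group generated by $\tilde S(F)$. It contains $S(F)$ with cyclic quotient.

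We recall some facts from [KS99, §§1.1, 1.3]. We have $Z_G(S^\natural)=S$. For $\eta\in\tilde S$, the group $S\cap G_\eta=S^\natural$ is a maximal torus of $G_\eta$. Conversely, for semisimple $\eta\in\tilde G(F)$, every maximal $F$-torus of $G_\eta$ arises in this way.

Let $R$ be the root system of $S$, and $R_{\mathrm{res}}$ the set of restrictions of roots to $S^\natural$. The fibres of $R\to R_{\mathrm{res}}$ are the $\theta_S$-orbits. Put $N_b=\sum_{\alpha\mapsto b}\alpha$, and let $W_b$ be the space of $F_b$-points of the $b$-weight space. Then
$$\mathfrak g=\mathfrak s\oplus\bigoplus_{b\in R_{\mathrm{res}}/\Gamma}W_b,$$
and $S^\dagger$ acts $F_b$-linearly on $W_b$. If $\delta\in\tilde S(F)$ corresponds to $\nu\theta\in T^*\theta$, then
$$\det(\delta-1\mid W_b)=\pm\bigl(N_b(\nu)-\varsigma_b\bigr).\tag{3.1}$$
Here the sign is independent of $\delta$, and $\varsigma_b$ is $-1$ if $b/2\in R_{\mathrm{res}}$ and $1$ otherwise.

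### 3.2. Topological Jordan decomposition

We call $\eta\in G^\dagger(F)$ *topologically semisimple* if the automorphism $[\eta]$ of $G$ has finite order prime to $p$. We call $\delta$ *bounded* if its eigenvalues on $\mathfrak g$ are units.

Let $\delta$ be bounded and regular semisimple. The topological Jordan decomposition [Spi08] of $[\delta]$ gives $\delta=\eta e^Y$, where $\eta$ is topologically semisimple and $Y\in\mathfrak g_\eta$ is topologically nilpotent and regular semisimple. The discriminant of $\delta$ in $\tilde G$ and that of $Y$ in $\mathfrak g_\eta$ have the same absolute value.

The building of $G_\eta$ is the set of $[\eta]$-fixed points in the building of $G$. At such a point, the Moy–Prasad lattices and positive-depth subgroups of $G_\eta$ are the $\eta$-fixed points of those of $G$. The reductive quotient for $G_\eta$ is the connected centralizer of $\eta$ in that for $G$. See [KP23, Chapter 12] and [Oi25, §5.3].

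We also use Glauberman's lemma [Isa76, 13.8, 13.9], which passes to inverse limits.

**Lemma 3.1.** *Let a finite cyclic group $A$ of order prime to $p$ act compatibly on a pro-$p$ group $P$ and on a profinite homogeneous space of $P$. Then the $A$-fixed points of the space form a single non-empty $P^A$-orbit.*

### 3.3. Fourier transforms of orbital integrals

Let $L$ be a connected reductive $F$-group, and let $X\in\mathfrak l^*$ and $Y\in\mathfrak l$ be regular semisimple. We write $\hat\iota^L(X,Y)$ for the normalized Fourier transform of the orbital integral, denoted $\widehat O^L_X(Y)$ in [FKS23].

Let $T$ be the centralizer of $Y$. For regular $X\in\mathfrak t^*$, let $\gamma^L_\psi(X,Y)$ be the Weil index of the quadratic form $Z\mapsto\frac12\langle X,[Z,[Z,Y]]\rangle$ on $\mathfrak l/\mathfrak t$. It is unchanged when $Y$ is multiplied by a square. Waldspurger's stationary phase formula [Wal95, Proposition VIII.1] states that, for $t\in F$ with $|t|$ large,
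$$\hat\iota^L(X,t^2Y)=\sum_{X'\in(L(F)\cdot X)\cap\mathfrak t^*}\gamma^L_\psi(X',Y)\,\psi(t^2\langle X',Y\rangle).\tag{3.2}$$

**Lemma 3.2.** *Let $B$ be a finite linear combination of functions $\hat\iota^L(X,-)$. Suppose that every Cartan subalgebra contains a non-empty open set of elements $Y$ such that $B(t^2Y)=0$ for $|t|\gg0$. Then $B=0$.*

*Proof.* Choose $Y$ in the open set so that the finitely many numbers $\langle X',Y\rangle$ occurring in (3.2) are distinct. For $a\ne0$, the average of $\psi(at^2)$ over $|t|=q^m$ vanishes for large $m$. Hence the functions $\psi(t^2\langle X',Y\rangle)$ are linearly independent near infinity. So every orbit meeting $\mathfrak t^*$ has coefficient zero. ∎

### 3.4. Symbols

Fix a twisted maximal torus $\tilde S$, a regular $\theta_S$-fixed element $X\in\mathfrak s^*$, and $\chi$-data for $R_{\mathrm{res}}$. For $\delta\in S^\dagger$, put
$$\mathcal D(\delta)=\prod_{b\in R_{\mathrm{res}}/\Gamma}\chi_b\bigl(\det\nolimits_{F_b}(\delta-1\mid W_b)\bigr)$$
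whenever the determinants are non-zero.

For $\alpha\mapsto b$, put $\chi_\alpha=\chi_b\circ\mathrm{Nr}_{F_\alpha/F_b}$. If $\alpha$ is symmetric, then so is $b$ and $F_\alpha=F_{\pm\alpha}F_b$. Hence the $\chi_\alpha$ are $\chi$-data for $R$, which we call the *inflated* data. For $t\in S(F)$ we have
$$\mathcal D(t)=\prod_{\alpha\in R/\Gamma}\chi_\alpha(\alpha(t)-1).\tag{3.3}$$

For symmetric $b$, let $\tau$ generate $\mathrm{Gal}(F_b/F_{\pm b})$. Then
$$h_b(Z,Z')=\langle X,[Z,\tau Z']\rangle$$
is a non-degenerate $S^\dagger$-invariant skew-hermitian form on $W_b$.

When $\eta$ acts semisimply on a space $W$, we write $W=W^\eta\oplus W'$, with $W'=(\eta-1)W$.

**Lemma 3.3.** *Let $\eta\in S(F)\cup\tilde S(F)$ be topologically semisimple. Let $Y\in\mathfrak s^\natural_{0+}$ be regular in $\mathfrak g_\eta$. Then*
$$d(\eta):=\mathcal D(\eta e^Y)\,\gamma_\psi^{G_\eta}(X,Y)^{-1}$$
*is independent of $Y$. It is a product of factors $d_b(\eta)$ over $R_{\mathrm{res}}/\Sigma$. If $b$ is asymmetric and $\chi_b=1$, then $d_b(\eta)=1$. If $b$ is symmetric, then*
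$$d_b(\eta)=\chi_b(y)^{\dim W_b^\eta}\,\chi_b\bigl(\det(\eta-1\mid W_b')\bigr)\,\gamma_b(y)^{-1}\tag{3.4}$$
*for any $y\in F_b^\times$ with $\tau y=-y$. Here $\gamma_b(y)$ is the Weil index of $\psi_{F_{\pm b}}(y\,h_b(Z,Z))$ on $W_b^\eta$.*

*Proof.* Put $m=\dim W_b^\eta$. The eigenvalues of $\eta-1$ on $W_b'$ are units. Hence $\det(\eta e^Y-1\mid W_b)$ equals $b(Y)^m\det(\eta-1\mid W_b')$ up to a principal unit. The quadratic form defining $\gamma_\psi^{G_\eta}(X,Y)$ is an orthogonal sum over $R_{\mathrm{res}}/\Sigma$.

For asymmetric $b$, the summand is hyperbolic, and $\chi_b(b(Y))\chi_{-b}(-b(Y))=\chi_b(-1)$ does not depend on $Y$.

For symmetric $b$, the summand is $\mathrm{Tr}_{F_{\pm b}/F}(b(Y)h_b(Z,Z))$. This gives (3.4) with $y=b(Y)$. Diagonalizing $h_b$ shows that $\gamma_b(cy)=\kappa_b(c)^m\gamma_b(y)$ for $c\in F_{\pm b}^\times$. So (3.4) is independent of $y$. ∎

**Definition 3.4.** Let $\vartheta$ be a $\theta_S$-invariant character of $S(F)$ with $\vartheta(e^Y)=\psi(\langle X,Y\rangle)$ for $Y\in\mathfrak s_{0+}$. A *symbol attached to $\vartheta$* is a function $\mathcal F=\tilde\vartheta\,\mathcal D$ on the regular elements of $\tilde S(F)$. Here $\tilde\vartheta\colon\tilde S(F)\to\mathbb C^\times$ satisfies $\tilde\vartheta(t\delta)=\vartheta(t)\tilde\vartheta(\delta)$ for $t\in S(F)$.

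The symbols attached to $\vartheta$ are proportional to each other. For topologically semisimple $\eta\in\tilde S(F)$, put $c_{\mathcal F}(\eta)=\tilde\vartheta(\eta)d(\eta)$. Then
$$\mathcal F(\eta e^Y)=c_{\mathcal F}(\eta)\,\gamma_\psi^{G_\eta}(X,Y)\,\psi(\langle X,Y\rangle).\tag{3.5}$$

We say that a function $\Phi$ on the regular semisimple elements of $\tilde G(F)$ *has symbol $\mathcal F$* if it vanishes at unbounded elements and satisfies
$$\Phi(\eta e^Y)=\sum_{\substack{g\in S(F)\backslash G(F)/G_\eta(F)\\ {}^g\eta\in\tilde S(F)}}c_{\mathcal F}({}^g\eta)\,\hat\iota^{G_\eta}({}^{g^{-1}}X,Y)\tag{3.6}$$
for all $\eta$ and $Y$ as in Section 3.2. The stabilizer of $X$ in $G^\dagger(F)$ is $S^\dagger$. So the sum runs over the finitely many $G_\eta(F)$-orbits of $\eta$-fixed points in $G(F)\cdot X$.

## 4. Non-singular supercuspidal representations

### 4.1. Non-singular pairs

Let $S$ be an elliptic maximal torus and $\vartheta$ a character of $S(F)$. Choose $X\in\mathfrak s^*$ with $\vartheta(e^Y)=\psi(\langle X,Y\rangle)$ on $\mathfrak s_{0+}$; it is unique modulo $\mathfrak s_0^*$. Put
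$$a_\alpha=\langle X,H_\alpha\rangle,\qquad r_\alpha=-\mathrm{val}(a_\alpha),\qquad R^0=\{\alpha\in R\mid r_\alpha\le0\}.$$
The set $R^0$ is independent of $X$, and is the root system of a twisted Levi subgroup $G^0$. We call $X$ *good* if $r_\alpha=0$ for all $\alpha\in R^0$.

Suppose that $I_F$ preserves a positive system in $R^0$. Let $S'$ be the maximal unramified subtorus of $S$, with splitting field $F'$. The pair $(S,\vartheta)$ is *non-singular* [Kal21a] if $\vartheta\circ\mathrm{Nr}_{F'/F}\circ y$ is non-trivial on $\mathcal O_{F'}^\times$ for every coroot $y$ of $S'$ in $G^0$.

**Lemma 4.1.** *Give the group of unitary characters $\lambda$ of $S(F)/S_{0+}$ its Haar probability measure. The set of $\lambda$ for which $(S,\vartheta\lambda)$ is singular has measure at most $4|R|/(q-1)$.*

*Proof.* We have $S'_0/S'_{0+}\cong X_*(S')/(q\sigma-1)X_*(S')$, where $\sigma$ has finite order and permutes the coroots [DL76, (5.2.2)]. The image of $\mathrm{Nr}\circ y$ is generated by the class of $y$. If this class has order $m$, the condition at $y$ fails on a set of measure at most $1/m$.

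Write $my=(q\sigma-1)y'$. Consider the $\sigma$-invariant seminorm $\|z\|=\max_a|\langle a,z\rangle|$, where $a$ runs over the roots of $S'$ in $G^0$. Then $4m\ge\|my\|\ge(q-1)\|y'\|\ge q-1$. ∎

We call $(\theta_S,\vartheta)$ *adapted* if $\vartheta|_{S_{0+}}$ is $\theta_S$-invariant and $R^0$ has a positive system stable under both $I_F$ and $\theta_S$.

**Lemma 4.2.** *If $(\theta_S,\vartheta)$ is adapted, then $X$ can be chosen good and $\theta_S$-fixed.*

*Proof.* By averaging, we may take $X$ to be $\theta_S$-fixed. The differential of the sum of the positive roots in $R^0$ is $\theta_S$-fixed and defined over an unramified extension. It pairs with each $H_\alpha$, $\alpha\in R^0$, to a unit. Hence each such $H_\alpha$ defines a non-zero linear map $(\mathfrak s_0^*/\mathfrak s_{0+}^*)^{\theta_S}\to\bar k$.

It remains to add to $X$ an element of $(\mathfrak s_0^*)^{\theta_S}$ whose reduction avoids at most $|R|$ proper affine subspaces. This is possible because $q>|R|$. ∎

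From now on, $X$ is always chosen in this way.

### 4.2. Yu's construction

We recall the construction from [Yu01], [HM08, §3], [Kal19, §3] and [Kal21a, §3].

Let $r_0<\dots<r_{n-1}$ be the positive values of $r_\alpha$. Let $G^i$ be the twisted Levi subgroup with roots $\{\alpha\mid r_\alpha<r_i\}$, and put $G^n=G$. Let $X^{(i)}$ be the projection of $X$ to the $G^i$-invariants of $(\mathfrak g^i)^*$, and put $X_i=X^{(i)}-X^{(i+1)}$, where $X^{(n+1)}=0$. For $i<n$, the element $X_i$ is $G^{i+1}$-generic of depth $r_i$.

Choose a character $\vartheta_i$ of $G^i(F)$, pulled back from a torus quotient, which is represented by $X_i$ on topologically unipotent elements. In the twisted setting we use the largest torus quotient on which $\tilde S$ acts trivially, so that $\vartheta_i$ is $S^\dagger$-invariant. The character $\vartheta_{-1}=\vartheta\prod_{i\ge0}\vartheta_i^{-1}$ of $S(F)$ has depth zero.

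Let $x$ be the point of the reduced building attached to $S$. Put
$$K^0=S(F)G^0_{x,0},\qquad J^{i+1}=(G^i,G^{i+1})_{x,(r_i,r_i/2)},\qquad K=K^0J^1\cdots J^n.$$

Let $V^i$ be the graded piece of $\mathfrak g^{i+1}/\mathfrak g^i$ of depth $r_i/2$ at $x$, with the symplectic pairing $\psi(\langle X,[Z,Z']\rangle)$. The map $e^Z\mapsto(\bar Z,\psi(\langle X_i,Z\rangle))$ sends $J^{i+1}$ to the Heisenberg group of $V^i$. We obtain a Heisenberg–Weil representation $\omega_i$ of $K^0\ltimes J^{i+1}$.

Let $\mathsf S\subset\mathsf G$ be the connected reductive quotients of $S_0\subset G^0_{x,0}$. The chosen positive system in $R^0$ gives a Borel subgroup of $\mathsf G_{\bar k}$, and hence a Deligne–Lusztig variety. Suppose that $\vartheta_{-1}|_{\mathsf S(k)}$ is non-singular in the sense of [DL76]. Then the $\vartheta_{-1}$-part of the cohomology lies in a single degree. It affords a representation $\rho_0$ of $K^0$, in which $t\in S(F)$ acts by $\vartheta_{-1}(t)[t]$.

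Define a representation of $K$ by
$$\rho(k_0j_1\cdots j_n)=\prod_{i=0}^n\vartheta_i(k_0j_1\cdots j_i)\cdot\rho_0(k_0)\otimes\bigotimes_{i=0}^{n-1}\omega_i(k_0)\,\omega_i(j_{i+1}).\tag{4.1}$$
Then $\pi^{\mathrm{Yu}}(S,\vartheta)=\operatorname{c-Ind}_K^{G(F)}\rho$ is supercuspidal of finite length, and is independent of the choices. Formula (4.1) also makes sense if $G^i=G^{i+1}$ for some $i$. In that case it agrees with the formula obtained by merging the two terms and multiplying their characters.

### 4.3. The formula of Fintzen–Kaletha–Spice

Let $e(L)$ be the Kottwitz sign of a reductive group $L$, and $T_L$ the minimal Levi subgroup of its quasi-split form. For tori $T$ and $T'$, we abbreviate the root number $\epsilon(X^*(T)_{\mathbb C}-X^*(T')_{\mathbb C},\psi)$, in Langlands' normalization, to $\epsilon(T-T')$. Put
$$\Delta_{\mathrm{II}}^{\mathrm{abs}}[\chi](t)=\prod_{\alpha\in R/\Gamma,\ \alpha(t)\ne1}\chi_\alpha\Bigl(\frac{\alpha(t)-1}{a_\alpha}\Bigr).$$

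Let $(S,\vartheta)$ be non-singular. In [FKS23], one attaches to $\vartheta|_{S_{0+}}$ a quadratic character $\zeta$ of $K^0$ and a set of $\chi$-data $\chi''$. The representation used to build $L$-packets is
$$\pi_{(S,\vartheta)}=\pi^{\mathrm{Yu}}(S,\vartheta\zeta).$$

**Theorem 4.3** ([FKS23, Theorem 4.3.5]). *The normalized character of $\pi_{(S,\vartheta)}$ is given by (3.6), for $\tilde G=G$, with coefficients*
$$c(t)=e(G)\,e(G_t)\,\epsilon(T_G-T_{G_t})\,\Delta_{\mathrm{II}}^{\mathrm{abs}}[\chi''](t)\,\vartheta(t).\tag{4.2}$$
*In particular, its value at $e^Y$ is $\hat\iota^G(X,Y)$.*

For any $\chi$-data $\chi$ on $R$, there is a character $\vartheta_\chi$ of $S(F)$, equal to $\vartheta$ on $S_{0+}$, such that
$$\Delta_{\mathrm{II}}^{\mathrm{abs}}[\chi]\,\vartheta_\chi=\Delta_{\mathrm{II}}^{\mathrm{abs}}[\chi'']\,\vartheta;\tag{4.3}$$
see [Kal19, §4.6].

**Corollary 4.4.** *The normalized character of $\pi_{(S,\vartheta)}$ has symbol*
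$$e(G)\,\epsilon(T_G-S)\,\Delta_{\mathrm{II}}^{\mathrm{abs}}[\chi]\,\vartheta_\chi.$$

*Proof.* Put $L=G_t$. Let $Q$ be the quadratic form on $\mathfrak l/\mathfrak s$ which is $[Z_\alpha,Z_{-\alpha}]/H_\alpha$ on each plane $\mathfrak l_\alpha\oplus\mathfrak l_{-\alpha}$. By Kottwitz's theorem [Kot16], the Weil index of $Q$ is $e(L)\epsilon(S-T_L)$.

On the same plane, the form defining $\gamma^L_\psi(X,Y)$ is $-Q$ multiplied by $-d\alpha(Y)a_\alpha$. For symmetric $\alpha$, the element $-a_\alpha^2$ is a norm. Hence
$$\gamma^L_\psi(X,Y)=e(L)\,\epsilon(T_L-S)\prod_\alpha\kappa_\alpha\bigl(d\alpha(Y)/a_\alpha\bigr),$$
where $\alpha$ runs over the symmetric $\Gamma$-orbits of roots of $L$. The product equals $\Delta_{\mathrm{II}}^{\mathrm{abs}}[\chi](te^Y)/\Delta_{\mathrm{II}}^{\mathrm{abs}}[\chi](t)$. So the coefficients defined by (3.5) are those of (4.2). The character vanishes at unbounded elements because all elements of $K$ are bounded. ∎

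## 5. Twisted character formula: preliminary form

In this section, $\tilde S$ is a twisted maximal torus with $S$ elliptic. We fix a $\theta_S$-invariant character $\vartheta$ such that $(\theta_S,\vartheta)$ is adapted and $\vartheta_{-1}|_{\mathsf S(k)}$ is non-singular.

### 5.1. Extension of the representation

The group $S^\dagger$ preserves $x$, the $G^i$, the $X_i$, the $\vartheta_i$, and the Borel subgroup of $\mathsf G_{\bar k}$. Since $S^\dagger/S(F)$ is cyclic, we can extend $\vartheta_{-1}$ to a character of $S^\dagger$, and each $\vartheta_i$ to a character of $S^\dagger G^i(F)$. Their product is an extension $\vartheta^\dagger$ of $\vartheta$ to $S^\dagger$.

The definitions of $\rho_0$ and $\omega_i$ now make sense on $K^{0\dagger}=S^\dagger G^0_{x,0}$. Thus (4.1) extends $\rho$ to $K^\dagger=S^\dagger K$. Compact induction gives an extension $\tilde\pi$ of $\pi^{\mathrm{Yu}}(S,\vartheta)$.

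Let $\dot\Theta_\rho$ be the character of $\rho$, extended by zero. For $f\in C_c^\infty(\tilde G(F))$, we have
$$\operatorname{tr}\tilde\pi(f)=\sum_{g\in G(F)/K}\int f(\delta)\,\dot\Theta_\rho(g^{-1}\delta g)\,d\delta.\tag{5.1}$$
Indeed, the terms are the traces of the diagonal blocks of $\tilde\pi(f)$ on $\bigoplus_g g\rho$. Almost all of them vanish, since $\tilde\pi(f)$ has finite rank.

### 5.2. Descent of the data

Let $\eta\in S(F)\cup\tilde S(F)$ be topologically semisimple. With $\varepsilon_V$ as in Appendix A, put
$$\varepsilon_0(\eta)=(-1)^{\mathrm{rk}_k\mathsf G_\eta-\mathrm{rk}_k\mathsf S_\eta},\qquad\varepsilon(\eta)=\varepsilon_0(1)\,\varepsilon_0(\eta)\prod_{i=0}^{n-1}\varepsilon_{V^i}(\eta).\tag{5.2}$$

Suppose that $\eta\in\tilde S(F)$. Then $S^\natural$ is elliptic in $G_\eta$. The coroots of $G_\eta$ are sums over $\theta_S$-orbits of coroots of $G$, possibly doubled. Their pairings with $X$ are therefore unit multiples of the $a_\alpha$. Consequently, $X$ is good for $G_\eta$, and its Levi sequence is $(G^i_\eta)$, possibly with repetitions. The roots of $G^0_\eta$ inherit an $I_F$-stable positive system.

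By Lemma 4.1, there is a non-singular pair $(S^\natural,\vartheta')$ in $G_\eta$ such that $\vartheta'$ is represented by $X$. Construct $\pi_{(S^\natural,\vartheta')}$ by (4.1), using the restrictions of $\vartheta_0,\dots,\vartheta_n$. The groups and spaces involved are $\mathsf G_\eta$, $(J^i)^\eta$ and $(V^i)^\eta$.

Let $K_X\subset G_\eta(F)$ be the inducing subgroup. Let $f_X$ be the character of the inducing representation on topologically unipotent elements, extended by zero. Its depth-zero factor is $\varepsilon_0(\eta)$ times the Green function $Q^{\mathsf G_\eta}_{\mathsf S_\eta}$. In particular, $f_X$ is independent of $\vartheta'$.

Now let $\eta\in\tilde G(F)$ be any topologically semisimple element. Suppose that $X'={}^gX$ is fixed by $\eta$, where $g\in G(F)$. Then $\eta\in{}^g\tilde S(F)$, and the conjugated data define $K_{X'}$ and $f_{X'}$. Put
$$c(X')=(\vartheta^\dagger\varepsilon)(g^{-1}\eta g).$$
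The sets $K_{X'}\cdot X'$ partition $(G(F)\cdot X)^\eta$. We call them *cells*.

### 5.3. The formula

**Proposition 5.1.** *For topologically unipotent $u\in G_\eta(F)$, we have*
$$\dot\Theta_\rho(\eta u)=\sum_{X'}c(X')\,f_{X'}(u),$$
*where $X'$ runs over representatives of the cells in $(K\cdot X)^\eta$.*

*Proof.* Suitable powers of $\eta u$ tend to $\eta$ modulo $Z_G(F)$. So $\eta u\in K^\dagger$ if and only if $\eta\in K^\dagger$ and $u\in K$. If $\eta\notin K^\dagger$, the index set is empty. If $u\notin K$, each $f_{X'}(u)$ is zero. We may therefore assume that $\eta\in K^\dagger$ and $u\in K$.

The group $K_+=G^0_{x,0+}J^1\cdots J^n$ is pro-$p$ and normal in $K^\dagger$. It acts transitively on $K^\dagger/K^{0\dagger}$. By Lemma 3.1, after conjugating by $K_+$ we may assume that $\eta\in K^{0\dagger}$.

The ways of writing an element of $K$ as $k'j_n$, with $k'\in K^0J^1\cdots J^{n-1}$ and $j_n\in J^n$, form a torsor under a pro-$p$ group. Repeated use of Lemma 3.1 thus writes every $\eta$-fixed element of $K$ as a product of $\eta$-fixed factors. Write $u=u_0j_1\cdots j_n$ in this way. The element $u_0$ is topologically unipotent and fixes $x$, so it lies in the parahoric subgroup $G^0_{\eta,x,0}$.

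We next describe the cells. We have $K_+\backslash(K\cdot X)=\mathsf G(k)/\mathsf S(k)$. Lemma 3.1 gives
$$K_+^\eta\backslash(K\cdot X)^\eta=\bigl(\mathsf G(k)/\mathsf S(k)\bigr)^\eta.$$
The same lemma for $G^0_{x,0+}$ shows that each class has a representative $X'={}^hX$ with $h\in G^0_{x,0}$. For such $X'$, the group $K_{X'}$ is generated by the stabilizer of $X'$ in $G_\eta(F)$ and by $G^0_{\eta,x,0}K_+^\eta$. So the cells are indexed by $\mathsf G_\eta(k)\backslash(\mathsf G(k)/\mathsf S(k))^\eta$.

Let $A$ be the image of $S^\dagger$ in $\mathrm{Aut}(\mathsf G)$, a finite group of order prime to $p$. Apply the character formula of Digne–Michel [DM94, Proposition 2.6] to $\mathsf S\rtimes A\subset\mathsf G\rtimes A$. It gives
$$\operatorname{tr}\rho_0(\eta u_0)=\varepsilon_0(1)\sum_h\vartheta_{-1}(h^{-1}\eta h)\,Q^{\mathsf G_\eta}_{({}^h\mathsf S)_\eta}(u_0),$$
where $h$ runs over the same index set.

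By Lemma A.1(1), the trace of $\omega_i(\eta u_0)\omega_i(j_{i+1})$ is $\varepsilon_{V^i}(\eta)$ times the trace of $(u_0,j_{i+1})$ in the Heisenberg–Weil representation of $(V^i)^\eta$. Neither $\varepsilon_{V^i}(\eta)$ nor $\vartheta_i(\eta)$, for $i\geq 0$, changes when $\eta$ is conjugated by $h$. Multiplying the factors in (4.1) gives the assertion. ∎

**Theorem 5.2.** *The function $\Phi_{\tilde\pi}$ vanishes at unbounded elements, and satisfies (3.6) with $c_{\mathcal F}$ replaced by $\vartheta^\dagger\varepsilon$.*

*Proof.* The first assertion follows from (5.1).

Let $\varphi$ be a test function on the regular semisimple, topologically unipotent elements of $G_\eta(F)$. For $g\in G(F)/K$, put
$$I_g=\int\varphi(u)\,\dot\Theta_\rho(g^{-1}\eta ug)\,du.$$
By Proposition 5.1, $I_g$ is the sum of $c(X')\int\varphi f_{X'}$ over the cells in $(gK\cdot X)^\eta$. The cells in the $G_\eta(F)$-orbit of $X'$ are indexed by $G_\eta(F)/K_{X'}$.

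Now apply (5.1) to $G_\eta$. It shows that almost all $I_g$ vanish, and that
$$\sum_gI_g=\sum_{X'\in(G(F)\cdot X)^\eta/G_\eta(F)}c(X')\operatorname{tr}\pi_{X'}(\varphi),$$
where $\pi_{X'}$ is the representation of $G_\eta(F)$ from Section 5.2.

The map $(g,u)\mapsto{}^g(\eta u)$ is submersive. Let $f$ be the push-forward of the product of $\varphi$ and the probability measure on a compact open subgroup of $G(F)$. For this $f$, (5.1) reads $\int\varphi(u)\Theta_{\tilde\pi}(\eta u)\,du=\sum_gI_g$, because averaging does not change a finitely supported sum. The last assertion of Theorem 4.3, applied to each $\pi_{X'}$, completes the proof. ∎

## 6. Twisted character formula: final form

Let $\tilde S$ be a twisted maximal torus with $S$ elliptic, and let $(\theta_S,\vartheta)$ be adapted. Fix minimal $\chi$-data for $R_{\mathrm{res}}$. The sign (5.2) does not involve $\vartheta_{-1}$, so it is defined in this generality.

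### 6.1. Computation of the signs

**Proposition 6.1.** *There is a character $\mu\colon S^\dagger\to\{\pm1\}$ such that*
$$\varepsilon(\eta)=\mu(\eta)\,d(\eta)/d(1)$$
*for every topologically semisimple $\eta\in S(F)\cup\tilde S(F)$.*

*Proof.* For two functions of $\eta$, write $f\sim f'$ if $f/f'$ is a constant multiple of a character $S^\dagger\to\{\pm1\}$. Since $\varepsilon(1)=1$, it suffices to prove $\varepsilon\sim d$.

For $\alpha\mapsto b$, put $r_b=r_\alpha$. Let $\mathrm{gr}_uW_b$ be the graded pieces of the Moy–Prasad filtration at $x$. They are representations of $S^\dagger$ over the residue field $k_b$ of $F_b$. The form $\langle X,[Z,Z']\rangle$ induces perfect pairings
$$\mathrm{gr}_uW_b\times\mathrm{gr}_{r_b-u}W_{-b}\to k_b,\tag{6.1}$$
as one checks over a tame splitting field. Put $V_b=\mathrm{gr}_{r_b/2}W_b$. Then $V^i$ is the sum of the $V_b$ over the $\Gamma$-orbits with $r_b=r_i$. Similarly, $\operatorname{Lie}\mathsf G/\operatorname{Lie}\mathsf S$ is the sum of the $V_b$ with $r_b=0$.

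We first factor $\varepsilon_0(\eta)$. It is $-1$ raised to the number of positive roots of $\mathsf G_\eta$ which Frobenius makes negative.

Let $r_b=0$. The positive system is stable under $I_F$ and $\theta_S$, so each inertia orbit in $\Sigma b$ is positive or negative. In particular, $b$ is not ramified. Each inertia orbit carries $\dim_{k_b}V_b^\eta$ roots of $\mathsf G_\eta$. Frobenius permutes the inertia orbits in $\Gamma b$ cyclically. Hence the number of positive inertia orbits in $\Sigma b$ which it makes negative is odd exactly when $b$ is symmetric. Therefore
$$\varepsilon_0(\eta)=\prod_{\substack{b\in R_{\mathrm{res}}/\Sigma\ \text{symmetric}\\ r_b=0}}(-1)^{\dim_{k_b}V_b^\eta}.$$
Thus $\varepsilon$ is, up to a constant, a product of factors $\varepsilon_b$ over $R_{\mathrm{res}}/\Sigma$. We show that $\varepsilon_b\sim d_b$ for each $b$.

For symmetric $b$, we use the expression of a Weil index as a Gauss sum. Put $u=(r_b-\mathrm{val}\,y)/2$. The function $\psi_{F_{\pm b}}(y\,h_b(Z,Z))$ is trivial on the lattice of depth $u+$ in $W_b^\eta$. By (6.1), the dual lattice is that of depth $u$. So $\gamma_b(y)$ is the normalized Gauss sum of $y\,h_b$ on $(\mathrm{gr}_uW_b)^\eta$.

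*Asymmetric case.* Here $d_b=1$. If $r_b=0$, then $\varepsilon_b=1$. If $r_b>0$, then $\varepsilon_b(\eta)=\mathrm{sgn}\det(\eta\mid V_b)$ by Lemma A.1(2).

*Unramified case.* Take $y$ to be a unit. Since $\chi_b$ is unramified, (3.4) gives $d_b(\eta)=\gamma_b(y)^{-1}$. The normalized Gauss sum of a hermitian form of dimension $m$ over a finite field is $(-1)^m$. So $d_b(\eta)=(-1)^{\dim_{k_b}V_b^\eta}$. This equals $\varepsilon_b(\eta)$ if $r_b=0$. If $r_b>0$, then $\varepsilon_b\sim d_b$ by Lemma A.1(3).

*Ramified case.* Here $r_b>0$. Take $y$ to be a uniformizer, and put $v=\mathrm{val}\,y$. The character $\chi_b$ is $\mathrm{sgn}$ on units, and $\chi_b(y)^2=\mathrm{sgn}(-1)$.

The involution $u\mapsto r_b-u$ of $\mathbb R/v\mathbb Z$ has the two fixed points $r_b/2$ and $(r_b-v)/2$. By (6.1), we obtain an $S^\dagger$-stable decomposition
$$\bigoplus_{u\in\mathbb R/v\mathbb Z}\mathrm{gr}_uW_b=V\oplus U\oplus(P\oplus P^*).$$
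Here $V=V_b$ is symplectic for $h_b$, and $U=\mathrm{gr}_{(r_b-v)/2}W_b$ is orthogonal for $y\,h_b$. Both $\dim W_b^\eta$ and the reduction of $\det(\eta-1\mid W_b')$ can be computed on this graded space.

We have $\gamma_b(y)=g_0^{\dim U^\eta}\mathrm{sgn}(\det U^\eta)$, where $g_0$ is the normalized quadratic Gauss sum. Since $g_0^2=\mathrm{sgn}(-1)$, the number $z=\chi_b(y)/g_0$ is $\pm1$. So (3.4) expresses $d_b(\eta)$ as the product of the following three quantities:
$$\mathrm{sgn}\bigl((-1)^{\dim V^\eta/2}\det(\eta-1\mid V')\bigr),$$
$$\mathrm{sgn}\bigl((-1)^{\dim P^\eta}\det(\eta-1\mid(P\oplus P^*)')\bigr),$$
$$z^{\dim U^\eta}\,\mathrm{sgn}\bigl(\det U^\eta\cdot\det(\eta-1\mid U')\bigr).$$
The first is a constant multiple of $\varepsilon_V(\eta)=\varepsilon_b(\eta)$. The second is a constant multiple of $\mathrm{sgn}\det(\eta\mid P)$, by Lemma A.1(2). Since $U=U^\eta\perp U'$, the third is a constant multiple of a quadratic character of $\mathrm O(U)$, by Lemma A.2. ∎

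### 6.2. Comparison with the untwisted formula

Now let $(S,\vartheta)$ be non-singular. Define $\vartheta_\chi$ by (4.3), using the inflated $\chi$-data. We do not yet assume that it is $\theta_S$-invariant.

**Proposition 6.2.** *We have $\vartheta\zeta\mu=\vartheta_\chi$ on $S(F)$.*

*Proof.* The two characters agree on $S_{0+}$. So it suffices to compare them at a topologically semisimple element $t$.

We have two formulas of the form (3.6) for the character of $\pi_{(S,\vartheta)}$. In Corollary 4.4, the coefficients are $c_0=\vartheta_\chi\,d/d(1)$, by (3.3) and because $c_0(1)=1$. In Theorem 5.2 for $\tilde G=G$, they are $c_1=\vartheta\zeta\mu\,d/d(1)$, by Proposition 6.1.

The Fourier transforms need not be linearly independent on topologically nilpotent elements. We therefore vary $\vartheta$. Replacing $\vartheta$ with $\vartheta\lambda$, for $\lambda$ as in Lemma 4.1, multiplies both $c_0$ and $c_1$ by $\lambda$. Thus, whenever $\vartheta\lambda$ is non-singular,
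$$\sum_{t'}(c_0-c_1)(t')\,A_{t'}(Y)\,\lambda(t')=0.\tag{6.2}$$
Here $t'$ runs over the $G(F)$-conjugates of $t$ in $S(F)$. The function $A_{t'}$ is the sum of the Fourier transforms in (3.6) with ${}^gt=t'$.

There are at most $|\Omega|$ elements $t'$. Their ratios have finite order, so they are distinct modulo the torsion-free group $S_{0+}$. A linear combination $f$ of at most $|\Omega|$ distinct characters of a compact abelian group satisfies $\|f\|_\infty^2\le|\Omega|\,\|f\|_2^2$. If $f\neq0$, it is therefore non-zero on a set of measure at least $1/|\Omega|$.

By Lemma 4.1 and the size of $q$, the left side of (6.2) vanishes for all $\lambda$. Hence $(c_0-c_1)(t)A_t(Y)=0$. By Section 5.2, $A_t$ is the normalized character near the identity of a non-zero representation of $G_t(F)$. It is not identically zero, so $c_0(t)=c_1(t)$. ∎

**Theorem 6.3.** *Suppose that $(S,\vartheta)$ is non-singular, $(\theta_S,\vartheta)$ is adapted, and $\vartheta_\chi$ is $\theta_S$-invariant. For every symbol $\mathcal F$ attached to $\vartheta_\chi$, the representation $\pi_{(S,\vartheta)}$ has an extension whose normalized twisted character has symbol $\mathcal F$.*

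*Proof.* The character $\mu|_{S(F)}$ is $\theta_S$-invariant because it extends to $S^\dagger$. By Proposition 6.2, so is $\vartheta\zeta$. Apply Theorem 5.2 to $\vartheta\zeta$. By Proposition 6.1, the resulting twisted character has symbol $d(1)^{-1}(\vartheta\zeta)^\dagger\mu\,\mathcal D$. This symbol is attached to $\vartheta_\chi$, so it is proportional to $\mathcal F$. We rescale the extension accordingly. ∎

## 7. $L$-packets and transfer factors

### 7.1. Parameters and endoscopic data

Let $\phi$ be a supercuspidal parameter, with $\hat M$, $\hat C$, $\hat T$ and $S$ as in the introduction. We recall the following from [Kal21a, §4] and [FKS23, §4.4].

A set of $\chi$-data gives a Langlands–Shelstad embedding ${}^Lj_\chi\colon{}^LS\to{}^LG$. Factoring $\phi$ through it gives a character $\vartheta_\chi$ of $S(F)$, whose dependence on $\chi$ is that of (4.3). The set $R^0$ is dual to the root system of $\hat M$. For each admissible embedding $j$, the pair $(jS,\vartheta_{\chi''}\circ j^{-1})$ is elliptic and non-singular, and $\pi_j$ is the associated representation. For a quasi-split group, the normalized stable character of the packet is
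$$S\Phi_\phi=\sum_j\Phi_{\pi_j},$$
summed over the rational classes of admissible embeddings. It is a stable function.

Fix an endoscopic datum $(H,\mathcal H,s)$ for $\tilde G$, with trivial class $\mathbf a$ [KS99, §2.1]. We regard $\mathcal H$ as a subgroup of ${}^LG$. After translating $s$ by $Z_{\hat G}$, we may assume that $\mathcal H$ is fixed pointwise by $[s]\circ{}^L\theta$. The fixed group of $[s]\circ\hat\theta$ has identity component $\hat H$, and its component group has order prime to $p$. Hence $1\rtimes P_F\subset\mathcal H$.

Choose a $z$-pair $(H_1,\hat\xi_1)$ [KS99, §2.2], with $H_1$ of dimension bounded in terms of $\dim G$. On $P_F$, the embedding $\hat\xi_1$ is given by a $W_F$-equivariant homomorphism to a finite $p$-subgroup of $Z_{\hat H_1}$. This extends to a cocycle of $W_F$, because $H^2(W_F/P_F,-)$ vanishes on finite $p$-groups. Twisting by its inverse, we may assume that $\hat\xi_1$ is the identity on $P_F$.

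Suppose from now on that $\phi(W_F)\subset\mathcal H$, and put $\phi_H=\hat\xi_1\circ\phi$. This parameter is supercuspidal, since $\phi$ has no invariants in the derived Lie algebra of $\hat G$.

**Lemma 7.1.** *Assume (Reg). After conjugating by $\hat G$, the torus $\hat T$ belongs to the fixed $\hat\theta$-stable splitting and contains $s$. The automorphism $\hat\theta|_{\hat T}$ is dual to an $F$-automorphism $\theta_S$ of $S$, and $(\theta_S,\vartheta_\chi)$ is adapted. The torus attached to $\phi_H$ is the preimage $S_1$ in $H_1$ of $S_H=S/(1-\theta_S)S$.*

*Proof.* Since $\hat C_H\subset\hat C$, condition (Reg) says that $Z_{\hat M}(\hat C_H)=\hat T$. The maximal torus of $\hat H$ attached to $\phi_H$ is $\hat T_H=Z_{\hat M\cap\hat H}(\hat C_H)$, so it lies in $\hat T$.

By [KS99, Theorem 1.1.A], $\hat T=Z_{\hat G}(\hat T_H)$, and it lies in an $[s]\circ\hat\theta$-stable Borel subgroup. Conjugating this Borel pair to the fixed one, we get $s\in\hat T$ and $\hat T_H=\hat T^{\hat\theta,\circ}$. As $\phi$ is fixed by $[s]\circ{}^L\theta$, its action on $\hat T$ commutes with $\hat\theta$, and $\phi|_{P_F}$ is $\hat\theta$-fixed.

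Finally, a generic cocharacter of $\hat C_H$ is regular in $\hat M$. It defines a positive system stable under $I_F$ and $\theta_S$. ∎

**Lemma 7.2.** *Condition (Reg) holds in each of the following cases.*

1. *$\hat M$ is a torus.*
2. *$G^*=\mathrm{Res}_{E/F}H_E$ for a cyclic extension $E/F$, and the endoscopic datum is that of base change.*
3. *$G$ and $S$ are unramified, and $G$ is adjoint.*
4. *Let $E$ be the splitting field of $S$. For every root $\beta$ of $\hat M$, the order of $\beta\circ\phi|_{I_E}$ exceeds that of every finite subgroup of $\mathrm{Aut}(X^*(\hat T))$.*

*Proof.* Case (1) is clear. In case (2), $\hat M$ is a product of $l$ copies of $\hat M\cap\hat H$, and $\hat C_H$ is embedded diagonally. Its centralizer is $\hat T_H^{\,l}$.

In case (3), $\hat G$ is simply connected, so $\hat H$ is the full fixed group of $[s]\circ\hat\theta$. Thus the projection of $\phi(I_F)$ to $\hat G$ lies in the Levi subgroup $\hat M\cap\hat H$ of $\hat H$. It is generated by a central subgroup and one semisimple element, so it lies in a maximal torus. Then $\hat C_H$ is a maximal torus of $\hat H$, and its centralizer in $\hat G$ is a torus.

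For (4), let $A\subset\mathrm{Aut}(\hat T)$ be the finite group generated by $\phi(I_F)$ and $[s]\circ\hat\theta$. Then $\hat C_H=\hat T^{A,\circ}$. If (Reg) fails, some root $\beta$ of $\hat M$ satisfies $\sum_{a\in A}a\beta=0$. The character $\beta\circ\phi|_{I_E}$ is trivial on $P_F$. Since $I_F/P_F$ is abelian and $\phi$ is fixed by $[s]\circ{}^L\theta$, this character is unchanged when $\beta$ is replaced with $a\beta$. So its order divides $|A|$. ∎

### 7.2. $L$-embeddings and inflation

Put $\hat G^1=\hat G^{\hat\theta,\circ}$. Let $T$ be an $F$-form of $T^*$ given by a cocycle with values in $\Omega^\theta$. Fix $\chi$-data for its restricted roots, with $\chi_{2b}=\chi_b$. Kottwitz–Shelstad [KS99, §4.4] use the resulting Langlands–Shelstad embedding
$${}^Lj^1_\chi\colon{}^L(T/(1-\theta)T)\to\hat G^1\rtimes W_F.$$
We need to compare it with the embedding used by Kaletha. For the analogous comparison for twisted Levi subgroups, see [Kal21b].

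**Lemma 7.3.** *The map $t\rtimes w\mapsto t\cdot{}^Lj^1_\chi(1\rtimes w)$ from ${}^LT$ to ${}^LG$ is $\hat T$-conjugate to the embedding ${}^Lj_\chi$ attached to the inflated $\chi$-data.*

*Proof.* Both maps send $w$ to an element $r(w)\,n(\omega(w))\rtimes w$, where $r$ is a cochain and $n$ is a Tits section [LS87, §2.6].

We first compare the Tits sections. Up to conjugacy, we may use any $\Gamma$-stable splitting of $\hat G^1$. To a $\hat\theta$-orbit of simple roots, attach the sum of the corresponding root vectors, multiplied by $\sqrt2$ if the orbit contains adjacent roots. The Tits lift of the corresponding simple reflection is then the same in $\hat G^1$ and in $\hat G$. For orthogonal roots this is immediate. In $\mathrm{SL}_3$, both lifts are the antidiagonal matrix with entries $1,-1,1$. Reduced expressions in $\Omega^\theta$ expand to reduced expressions in $\Omega$, so the two sections agree on $\Omega^\theta$.

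We next describe the cochains. A set of $\chi$-data on $R$ determines a $W_F$-equivariant complex line bundle $(\mathcal L_\alpha)$ on $R$, with $W_{F_\alpha}$ acting on $\mathcal L_\alpha$ by $\chi_\alpha$. The axioms of $\chi$-data provide an invariant symplectic form on $\bigoplus\mathcal L_\alpha$ which pairs $\mathcal L_\alpha$ with $\mathcal L_{-\alpha}$. For a gauge $\mathsf p\colon R\to\{\pm1\}$, choose bases $e_\alpha$ with $\langle e_\alpha,e_{-\alpha}\rangle=\mathsf p(\alpha)$. We claim that, up to a coboundary,
$$r_{\mathsf p}(w)=\prod_{\mathsf p(\alpha)=1}\bigl(w\,e_{w^{-1}\alpha}/e_\alpha\bigr)^{\alpha},\tag{7.1}$$
where $\alpha$ is regarded as a cocharacter of $\hat T$.

A change of bases alters the right side by a coboundary. For the gauge and the coset representatives $w_i$, $v_1$ of [LS87, §2.5], take $e_{\pm w_i^{-1}\alpha}=w_i^{-1}e_{\pm\alpha}$, and $e_{-\alpha}=v_1^{-1}e_\alpha$ if $\alpha$ is symmetric. Then (7.1) is the definition given there.

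To pass to another gauge $\mathsf q$, negate $e_\alpha$ when $\mathsf p(\alpha)=-1$ and $\mathsf q(\alpha)=1$. This multiplies (7.1) by $(-1)^\alpha$ for each $\alpha$ such that
$$\bigl(\mathsf p(\alpha),\mathsf p(w^{-1}\alpha),\mathsf q(\alpha),\mathsf q(w^{-1}\alpha)\bigr)=(1,-1,1,1)\ \text{ or }\ (1,1,-1,1).$$
That product is the change-of-gauge cochain of [LS87, §2.4]. This proves the claim.

The line bundle for the inflated data is the pull-back of the one on $R_{\mathrm{res}}$. Use the gauge of positive roots and the pulled-back bases, with the same basis for $b$ and $2b$. Then (7.1) becomes
$$\prod_{b>0\text{ indivisible}}\bigl(w\,e_{w^{-1}b}/e_b\bigr)^{N_b+N_{2b}},$$
where $N_{2b}=0$ if $2b\notin R_{\mathrm{res}}$. The elements $N_b+N_{2b}$ are the coroots of $\hat G^1$. So this is (7.1) for $\hat G^1$. ∎

### 7.3. Transfer factors along a twisted torus

Let $\Delta$ be any normalization of the transfer factor $\Delta'$ of [KS12], with $\Delta_{\mathrm{IV}}$ omitted. This is the version compatible with the classical Langlands correspondence for tori; see also [MW16, I.2.2].

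Let $\tilde T$ be a twisted maximal torus and $T_H$ a maximal torus of $H$. A $\tilde T$-stable Borel subgroup containing $T$, and a Borel subgroup containing $T_H$, determine a map over $\bar F$
$$\xi\colon\tilde T\cong T^*\theta\to T^*/(1-\theta)T^*\cong T_H.$$
Following [Wal08], we call $\xi$ a *diagram* if it is defined over $F$. We also write $\xi$ for the induced isomorphism $\mathfrak t^\natural\to\mathfrak t_H$. For strongly regular $\delta\in\tilde T(F)$, the map $\xi\mapsto\xi(\delta)$ identifies $H(\bar F)$-conjugacy classes of diagrams with source $\tilde T$ and stable classes of norms of $\delta$ [KS99, §3.3].

Fix a diagram and minimal $\chi$-data for $\tilde T$. Each root of $T_H$ is a positive multiple of some $N_b$, and we give it the character $\chi_b$. This defines a function $\mathcal D_H$ on $T_H(F)$. It also defines an embedding ${}^Lj^H_\chi\colon{}^LT_1\to{}^LH_1$, where $T_1$ is the preimage of $T_H$.

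For $w\in W_F$, choose $h(w)\in\mathcal H$ above $w$ which induces on $\hat T$ the Galois action dual to that of $T$. Write
$$h(w)=a(w)\,{}^Lj^1_\chi(1\rtimes w),\qquad\hat\xi_1(h(w))=a_1(w)\,{}^Lj^H_\chi(1\rtimes w).$$
Then $(a_1^{-1},a)$ is a cocycle with values in the dual of the torus $T_1\times_{T_H}T$, independent of $h$. Let $\lambda_\xi$ be the corresponding character. It has depth zero, since we may take $h(w)=1\rtimes w$ on $P_F$.

Let $\delta\in\tilde T(F)$ be strongly regular, and let $\gamma_1\in T_1(F)$ lift $\gamma=\xi(\delta)$. The definition of the transfer factor gives
$$\Delta(\gamma_1,\delta)=\Lambda(\gamma_1,\delta)\,\frac{\mathcal D(\delta)}{\mathcal D_H(\gamma)},\qquad\Lambda(t_1\gamma_1,t\delta)=\lambda_\xi(t_1,t)\,\Lambda(\gamma_1,\delta)\tag{7.2}$$
for $(t_1,t)\in(T_1\times_{T_H}T)(F)$. Indeed, the three terms of $\Delta$ behave as follows.

- $\Delta_{\mathrm I}$ depends only on the diagram.
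- By (3.1) and [KS99, §4.3], $\Delta_{\mathrm{II}}$ is a constant multiple of $\mathcal D(\delta)/\mathcal D_H(\gamma)$.
- $\Delta_{\mathrm{III}}$ pairs a hypercohomology class built from $(\gamma_1,\delta)$ with a fixed dual class [KS99, §4.4]. Translation multiplies the first class by the image of $(t_1,t)$, on which the pairing is the Langlands pairing. With the signs of [KS12, §§4–5], this multiplies $\Delta_{\mathrm{III}}^{-1}$ by $\lambda_\xi(t_1,t)$.

### 7.4. Transfer of symbols

Assume (Reg), and use the notation of Lemma 7.1. Fix minimal $\chi$-data for the restricted roots of $S$, and inflate them to $R$. Let $\vartheta_\chi$ and $\vartheta_H$ be the resulting characters of $S(F)$ and $S_1(F)$.

The image of ${}^Lj_\chi^1$ is ${}^L\theta$-fixed, and $\phi$ is fixed by $[s]\circ{}^L\theta$. By Lemma 7.3, $\hat\theta$ changes the parameter of $\vartheta_\chi$ by a coboundary. So $\vartheta_\chi$ is $\theta_S$-invariant.

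Choose $X$ as in Lemma 4.2. It is the pull-back of an element $X_H\in\mathfrak s_H^*\subset\mathfrak s_1^*$. The parameters of $\vartheta_\chi$ and $\vartheta_H$ agree on $P_F$, so $X_H$ represents $\vartheta_H$. It is good because the coroots of $H$ are images of coroots of $G$. Put
$$\mathcal F_H=\epsilon(T_{H_1}-S_1)\,\Delta_{\mathrm{II}}^{\mathrm{abs}}[\chi]\,\vartheta_H.$$
By Corollary 4.4, the summand of $S\Phi_{\phi_H}$ indexed by an admissible embedding $j_H$ has symbol $\mathcal F_H\circ j_H^{-1}$. We use one such embedding to regard $S_H$ as a maximal torus of $H$.

For an admissible embedding $j\colon S\to G$, put
$$\tilde S_j=\{\delta\in\tilde G\mid[\delta]\circ j=j\circ\theta_S\}.$$
We call $j$ *$\theta$-stable* if $\tilde S_j(F)\neq\emptyset$. Equivalently, its rational class is fixed by $j\mapsto[\delta]\circ j\circ\theta_S^{-1}$ for $\delta\in\tilde G(F)$. In this case $\tilde S_j$ is a twisted maximal torus. The identifications of $S$ with $T^*$ and of $S_H$ with $T^*/(1-\theta)T^*$ give a map $\xi_j\colon\tilde S_j\to S_H$.

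**Lemma 7.4.** *For a twisted maximal torus $\tilde T$, the map $j\mapsto\xi_j$ is a bijection from admissible embeddings with $\tilde S_j=\tilde T$ to diagrams $\tilde T\to S_H$.*

*Proof.* Drop the rationality requirement on both sides. Each set becomes a torsor under $\Omega^\theta$, which acts faithfully on $T^*/(1-\theta)T^*$. Elements of $\Omega^\theta$ have $\theta$-fixed representatives, so the map is $\Omega^\theta$-equivariant. It is therefore bijective. It is also Galois-equivariant, since $S$ and $S_H$ are twisted by the same cocycle in $\Omega^\theta$. Take Galois-fixed points. ∎

**Proposition 7.5.** *Let $j$ be $\theta$-stable. For strongly regular $\delta\in\tilde S_j(F)$ and a lift $\gamma_1$ of $\xi_j(\delta)$, put*
$$\mathcal F_j(\delta)=\Delta(\gamma_1,\delta)\,\mathcal F_H(\gamma_1).$$
*Then $\mathcal F_j$ is the restriction of a symbol attached to $\vartheta_\chi\circ j^{-1}$.*

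*Proof.* For the diagram $\xi_j$, we may take $h=\phi$. Then $a_1$ is the parameter of $\vartheta_H$. By Lemma 7.3, $a$ is the parameter of $\vartheta_\chi$. Hence $\lambda_{\xi_j}(t_1,jt)=\vartheta_H(t_1)^{-1}\vartheta_\chi(t)$. Since $\mathcal F_H$ is a constant multiple of $\vartheta_H\mathcal D_H$, the assertion follows from (7.2). ∎

We let $\tilde\pi_j$ be the extension of $\pi_j$ with symbol $\mathcal F_j$ given by Theorem 6.3. Since $\Delta$ is invariant under $G(F)$-conjugation, $\Phi_{\tilde\pi_j}$ depends only on the rational class of $j$.

## 8. Twisted endoscopic character relation

### 8.1. Waldspurger's theorems

Let $\eta\in\tilde G(F)$ and $\eta_H\in H(F)$ be semisimple, with $H_{\eta_H}$ quasi-split. Let $\eta_1\in H_1(F)$ lift $\eta_H$. We lift topologically unipotent elements of $H(F)$ to topologically unipotent elements of $H_1(F)$. The choice is immaterial because the $z$-pair is tame.

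Let $\mathfrak c$ be a class of diagrams sending $\eta$ to $\eta_H$, under conjugation by $G_\eta(\bar F)\times H_{\eta_H}(\bar F)$. We call $Y\in\mathfrak g_\eta$ *generic* if it is regular semisimple in $\mathfrak g$, and then put $\tilde T_Y=Z_G(Y)\eta$. Let $\mathfrak c(Y)$ be the set of $H_{\eta_H}(\bar F)$-classes of diagrams in $\mathfrak c$ with source $\tilde T_Y$.

**Theorem 8.1** ([Wal08, §§3.5–3.9]). *There exist an endoscopic group $\bar H$ of $G_{\eta,\mathrm{sc}}$, a non-standard endoscopic triple relating $\bar H_{\mathrm{sc}}$ and $H_{\eta_H,\mathrm{sc}}$, and an isomorphism of centres*
$$\mathfrak z(\mathfrak h_{\eta_H})\cong\mathfrak z(\mathfrak g_\eta)\oplus\mathfrak z(\bar{\mathfrak h})$$
*with the following properties. For generic $Y$, the stable classes of the $\xi(Y)$, $\xi\in\mathfrak c(Y)$, correspond bijectively to the stable classes $\bar Y$ in $\bar{\mathfrak h}$ which match the derived component $Y_{\mathrm{sc}}$. The components of $\xi(Y)$ and $Y$ in $\mathfrak z(\mathfrak g_\eta)$ agree. For $Y$ near zero, $\Delta(\eta_1e^{\xi(Y)},\eta e^Y)$ is a constant multiple of the Lie algebra transfer factor at $(\bar Y,Y_{\mathrm{sc}})$.*

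**Theorem 8.2** ([Wal97, Wal06, Wal08, Ngô10]; see [MW16, I.4.10]). *Standard and non-standard endoscopic transfer on Lie algebras commute with the Fourier transform, up to non-zero constants.*

We do not need the values of the constants in either theorem.

### 8.2. The main theorem

**Theorem 8.3.** *Let $p$ be as in Section 2.2. Let $\phi\colon W_F\to\mathcal H$ be a supercuspidal parameter of $G$ satisfying (Reg). For every strongly regular $\delta\in\tilde G(F)$,*
$$\sum_\gamma\Delta(\gamma_1,\delta)\,S\Phi_{\phi_H}(\gamma_1)=\sum_j\Phi_{\tilde\pi_j}(\delta).\tag{8.1}$$
*Here $\gamma$ runs over the stable classes of norms of $\delta$, and $\gamma_1\in H_1(F)$ is any lift. The index $j$ runs over the rational classes of $\theta$-stable admissible embeddings.*

*Proof.* Suppose first that $\delta$ is unbounded. Then the right side vanishes. Since $S$ is elliptic, every rational central cocharacter of $H$ is killed by all the $N_b$. If a norm of $\delta$ were bounded, its valuation would be central in $H$, so all the $N_b(\nu)$ would be units. Then $\delta$ would be bounded. So all norms are unbounded, and the left side vanishes too.

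Now fix a topologically semisimple $\eta\in\tilde G(F)$. Both sides are locally constant. It therefore suffices to treat $\delta=\eta e^Y$ with $Y$ generic and topologically nilpotent; such elements are strongly regular.

*Step 1: extension of both sides to the Lie algebra.*

Consider the images of $\eta$ under diagrams. They are topologically semisimple by (3.1), and they lie in finitely many stable classes. In each class choose a representative $\eta_H$ with $H_{\eta_H}$ quasi-split [Kot82, Lemma 3.3], and a lift $\eta_1$. Let $m(\eta_H)$ be the number of $F$-points of $\pi_0(Z_H(\eta_H))$.

Maximal tori transfer to quasi-split inner forms. Hence each $H(\bar F)$-class of diagrams with source $\tilde T_Y$ contains diagrams sending $\eta$ to exactly one of the $\eta_H$. For the same reason, these diagrams form exactly $m(\eta_H)$ classes under $H_{\eta_H}(\bar F)$.

By Theorem 4.3, for topologically nilpotent $Y_H$ we have $S\Phi_{\phi_H}(\eta_1e^{Y_H})=A_{\eta_H}(Y_H)$, where
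$$A_{\eta_H}(Y_H)=\sum_{j_H}c_{j_H}\,\hat\iota^{H_{\eta_H}}(j_HX_H,Y_H).$$
The sum runs over the $H_{\eta_H}(F)$-classes of admissible embeddings whose image contains $\eta_H$. By (4.2), the coefficient $c_{j_H}$ depends only on $j_H^{-1}(\eta_1)$. So $A_{\eta_H}$ is a combination of Fourier transforms of stable orbital integrals. It is defined at all regular semisimple $Y_H$.

Put $\Delta_\xi(Y)=\Delta(\eta_1e^{\xi(Y)},\eta e^Y)$. Since $\lambda_\xi$ has depth zero, (7.2) and Lemma 3.3 show that this is unchanged when $Y$ is multiplied by a square and remains topologically nilpotent. We use this invariance to extend $\Delta_\xi$ to all generic $Y$. Define
$$B(Y)=\sum_{\eta_H}\frac1{m(\eta_H)}\sum_{\mathfrak c}\sum_{\xi\in\mathfrak c(Y)}\Delta_\xi(Y)\,A_{\eta_H}(\xi(Y)),$$
$$B'(Y)=\sum_jc_{\mathcal F_j}(\eta)\,\hat\iota^{G_\eta}(jX,Y).$$
In $B'$, the index $j$ runs over the $G_\eta(F)$-classes of admissible embeddings with $\eta\in\tilde S_j$. For topologically nilpotent $Y$, the numbers $B(Y)$ and $B'(Y)$ are the two sides of (8.1). We prove that $B=B'$ on all generic elements.

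*Step 2: $B$ is a finite combination of functions $\hat\iota^{G_\eta}(X',-)$.*

Fix $\eta_H$ and $\mathfrak c$. Lie algebra transfer factors are also invariant under multiplication by squares. So the proportionality in Theorem 8.1 holds for $\Delta_\xi(Y)$ at all generic $Y$.

Each stable summand of $A_{\eta_H}$ is the product of a character of the centre and the Fourier transform of a stable orbital integral for $H_{\eta_H,\mathrm{sc}}$. By the non-standard case of Theorem 8.2, it is a multiple of a character of $\mathfrak z(\mathfrak g_\eta)$ times the Fourier transform of a stable orbital integral on $\bar{\mathfrak h}$. The latter orbit is $G_\eta$-regular, because $X$ is regular in $\mathfrak g^*$.

By the standard case of Theorem 8.2, the sum over $\mathfrak c(Y)$ is a combination of Fourier transforms of regular semisimple $G_{\eta,\mathrm{sc}}(F)$-orbits in $\mathfrak g_\eta^*$. This sum is $G_\eta(F)$-invariant. Averaging, we may replace these orbits with $G_\eta(F)$-orbits.

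*Step 3: behaviour at infinity.*

Let $Y$ be generic and topologically nilpotent, put $\delta=\eta e^Y$, and let $|t|$ be large. Let $\xi\colon\tilde T_Y\to T_H$ be a diagram occurring in $B(Y)$, and put $\gamma_1=\eta_1e^{\xi(Y)}$. By (3.2) and (3.5),
$$A_{\eta_H}(t^2\xi(Y))=\sum_{j_H(S_H)=T_H}\mathcal F_H(j_H^{-1}\gamma_1)\,\psi\bigl((t^2-1)\langle j_HX_H,\xi(Y)\rangle\bigr).$$

As $j_H$ varies, $j_H^{-1}\circ\xi$ runs once through the diagrams $\tilde T_Y\to S_H$ which are conjugate to $\xi$. By Lemma 7.4, each of these is $\xi_j$ for a unique $j$ with $\tilde S_j=\tilde T_Y$. For this $j$, we have $\langle j_HX_H,\xi(Y)\rangle=\langle jX,Y\rangle$. The transfer factor depends only on the stable class of $\gamma_1$, so
$$\Delta_\xi(Y)\,\mathcal F_H(j_H^{-1}\gamma_1)=\mathcal F_j(\delta).$$
Each conjugacy class of diagrams has total weight one in $B$. Therefore
$$B(t^2Y)=\sum_{\tilde S_j=\tilde T_Y}\mathcal F_j(\delta)\,\psi\bigl((t^2-1)\langle jX,Y\rangle\bigr).$$

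By (3.2) and (3.5) again, the right side is also $B'(t^2Y)$. By Step 2, Lemma 3.2 applies to $B-B'$, and gives $B=B'$. ∎

**Remark 8.4.** The proof of Theorem 6.3 describes $\tilde\pi_j$ explicitly. It is induced from the extension of $\rho$ in which a topologically semisimple element $\eta\in\tilde S_j(F)$ acts by
$$c_{\mathcal F_j}(\eta)\,\varepsilon(\eta)\cdot[\eta]\otimes\bigotimes_i\omega_i(\eta).$$
Its character is a combination of the twisted characters of the $\theta$-stable constituents of $\pi_j$. This gives (1.1).

Suppose that $\phi$ is regular. Then the $\pi_j$ are irreducible and pairwise inequivalent. By Corollary 4.4, twisting by $\delta\in\tilde G(F)$ corresponds to $j\mapsto[\delta]\circ j\circ\theta_S^{-1}$. So every $\theta$-stable member of $\Pi_\phi$ occurs in (8.1) exactly once, with a non-zero coefficient.

### 8.3. Cyclic base change

Let $H'$ be a connected reductive $F$-group with quasi-split inner form $H$. Let $E/F$ be cyclic of degree $l$, with Galois group generated by $\sigma$. Put $G=\mathrm{Res}_{E/F}H'_E$ and $\tilde G=G\sigma$. For $g\in H'(E)$ with $g\sigma$ strongly regular, let $\mathcal Ng$ be its norm, which is a stable class in $H(F)$ [Kot82].

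**Corollary 8.5.** *Let $p$ be as in Section 2.2. Let $\phi_H$ be a parameter of $H$ whose restriction to $W_E$ is supercuspidal, and let $\phi$ be the corresponding parameter of $G$. Then*
$$\sum_j\Theta_{\tilde\pi_j}(g\sigma)=S\Theta_{\phi_H}(\mathcal Ng),$$
*where $S\Theta_{\phi_H}$ is the unnormalized stable character and $j$ runs over the $\sigma$-stable classes of admissible embeddings for $\phi$.*

*Proof.* Condition (Reg) holds by Lemma 7.2(2). The base change datum has $s=1$ and $\mathcal H=\hat G^1\rtimes W_F$, so its transfer factor can be normalized to be $1$ on all related pairs. Each $g\sigma$ has a single stable class of norms, and the two discriminants agree. Apply Theorem 8.3. ∎

## Appendix A. Some facts on finite classical groups

Let $V$ be a symplectic space over a finite field of odd characteristic $p$, and let $\omega_V$ be a Heisenberg–Weil representation. If $g\in\mathrm{Sp}(V)$ and $g-1$ is invertible, then
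$$\operatorname{tr}\omega_V(g)=\mathrm{sgn}\bigl((-1)^{\dim V/2}\det(g-1)\bigr);\tag{A.1}$$
see [Gér77, Theorem 4.9.1]. For semisimple $\eta\in\mathrm{Sp}(V)$, put $V'=(\eta-1)V$ and
$$\varepsilon_V(\eta)=\mathrm{sgn}\bigl((-1)^{\dim V'/2}\det(\eta-1\mid V')\bigr).$$
This sign is unchanged by restriction of scalars.

**Lemma A.1.**

1. *Let $u\in\mathrm{Sp}(V)$ be unipotent and commute with $\eta$. Let $j$ lie in the Heisenberg group of $V^\eta$. Then*
$$\operatorname{tr}\bigl(\omega_V(\eta u)\omega_V(j)\bigr)=\varepsilon_V(\eta)\operatorname{tr}\bigl(\omega_{V^\eta}(u)\omega_{V^\eta}(j)\bigr).$$
2. *If $\eta$ preserves both summands of a polarization $V=P\oplus P^*$, then $\varepsilon_V(\eta)=\mathrm{sgn}\det(\eta\mid P)$.*
3. *If $V$ is skew-hermitian over $\mathbb F_{q_0^2}$ and $\eta$ is unitary, then $\varepsilon_V(\eta)=(-1)^{\dim V'}(\det\eta)^{(q_0+1)/2}$. Here the dimension and determinant are taken over $\mathbb F_{q_0^2}$.*

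*Proof.* For (1), we have $\omega_V=\omega_{V^\eta}\otimes\omega_{V'}$. On $V'$, the elements $\eta u$ and $\eta$ have the same eigenvalues. Apply (A.1).

Assertion (2) follows from
$$\det(\eta^{-1}-1\mid P')=(-1)^{\dim P'}\det(\eta\mid P)^{-1}\det(\eta-1\mid P').$$

For (3), put $m=\dim V'$ and $D=\det(\eta-1\mid V')$, both over $\mathbb F_{q_0^2}$. The same identity gives $D^{q_0-1}=(-1)^m(\det\eta)^{-1}$. Hence
$$\varepsilon_V(\eta)=\bigl((-1)^mD^{q_0+1}\bigr)^{(q_0-1)/2}=(-1)^{mq_0}(\det\eta)^{-(q_0+1)/2}.$$
Since $q_0$ is odd and $(\det\eta)^{q_0+1}=1$, this is the assertion. ∎

**Lemma A.2.** *Let $U$ be a non-degenerate orthogonal space over a finite field of odd characteristic, and let $z=\pm1$. On semisimple elements of $\mathrm O(U)$, the function*
$$\eta\mapsto z^{\dim U'}\,\mathrm{sgn}\bigl(\det U'\cdot\det(\eta-1\mid U')\bigr)$$
*agrees with a character $\mathrm O(U)\to\{\pm1\}$.*

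*Proof.* On $U'$, write $\eta=(-1)(-\eta)$. The spinor norm of $-1$ is $\det U'$. The element $-\eta$ has no eigenvalue $-1$, so its spinor norm is $\det\bigl(\frac{1-\eta}2\mid U'\bigr)$ by [Zas62]. Thus our function is the sign of the spinor norm of $\eta$, multiplied by $(z\,\mathrm{sgn}(-2))^{\dim U'}$. The last factor is a character because $(-1)^{\dim U'}=\det\eta$. ∎
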